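\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{defn}{Definition}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\vol}{\mathrm{vol}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\title{Intrinsically harmonic $2$-forms on $4$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a closed connected oriented $4$-manifold and $\omega$ a closed
$2$-form on it, generic in the sense of Martinet. We prove that $\omega$ is
harmonic for some Riemannian metric if and only if either $\omega$ is
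symplectic, or $\omega$ is not exact and the intersection form of $M$ is
indefinite. Together with the theorems of Calabi and Honda, this solves
Calabi's problem for generic forms of every degree in dimension four.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

A closed form on an oriented $n$-manifold is \emph{intrinsically harmonic} if
some Riemannian metric makes it co-closed. Calabi \cite{Ca} asked for a
description of these forms which does not mention metrics. We begin with what
is known. Call a $k$-form \emph{transitive} if each point outside its zero set
lies on a closed $k$-dimensional submanifold on which it is a volume form.

\begin{theorem}[Calabi \cite{Ca}, Honda \cite{Ho1}]
Let $k\in\{1,n-1\}$. On a closed connected oriented $n$-manifold, a closed
$k$-form with nondegenerate zeros is intrinsically harmonic exactly when it is
transitive and intrinsically harmonic near its zeros.
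\end{theorem}

Latschev \cite{La} relaxed the hypothesis on the zeros, and in degree $1$
Volkov removed it.

\begin{theorem}[Volkov \cite{Vo}]
The same criterion holds for all closed $1$-forms.
\end{theorem}

The first case left open is that of a $2$-form on a $4$-manifold. Symplectic
forms are harmonic for every compatible metric. For forms of constant rank $2$
Volkov showed that transitivity is not sufficient, and that the problem is
equivalent to finding a complementary foliation defined by a closed form
(\cite[Section 4]{Vo}, see also \cite{FM}). He pointed out that this leaves
nonconstant rank untouched. The closest result there is that of Honda
\cite{Ho2}: subject to a cohomological condition, intrinsic harmonicity of a
transverse $2$-form is an open property within its cohomology class. The
characterization of generic harmonic $2$-forms on $4$-manifolds is singled out
as an open problem in Bande's survey \cite[Question 4]{Ba}.

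We give this characterization, with the following meaning of ``generic''.

\begin{defn}
A closed $2$-form $\omega$ on a $4$-manifold is generic if it satisfies two
conditions.
\begin{itemize}
\item[(a)] The form $\omega^2$ is transverse to the zero section. Then
$Z=\{\omega^2=0\}$ is a hypersurface, possibly empty, along which
$\K=\ker\omega$ is a plane field.
\item[(b)] The derivative of $\omega^2$ along $\K$, a section of a plane bundle
over $Z$, is transverse to the zero section. Then
$\Lambda=\{p\in Z:\K_p\subset T_pZ\}$ is a curve, possibly empty.
\end{itemize}
\end{defn}

Generic forms have no zeros. On a closed manifold they are $C^\infty$-open and
dense in each cohomology class (Martinet \cite{Ma}). Those with
$\Lambda=\emptyset$ are the folded symplectic forms of \cite{CGW}. Below, a
symplectic form may induce either orientation, and ``indefinite'' means that
$b^+>0$ and $b^->0$.

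\begin{theorem}\label{main}
A generic closed $2$-form $\omega$ on a closed connected oriented $4$-manifold
$M$ is intrinsically harmonic if and only if one of the following holds:\\
(a) the form $\omega$ is symplectic;\\
(b) the form $\omega$ is not exact and the intersection form of $M$ is
indefinite.
\end{theorem}

Thus no obstruction comes from the topology of $Z$, from the dynamics of the
characteristic foliation on $Z$, or from the symplectic topology of
$M\setminus Z$.

\begin{corollary}\label{dense}
If the intersection form of $M$ is indefinite, then each nonzero class in
$H^2(M;\R)$ contains an open dense set of intrinsically harmonic forms.
\end{corollary}

In degrees $1$ and $n-1$ the possible Hodge duals of a form at a point make up
a convex cone, so local solutions can be added. Here the dual $\psi$ has to
satisfy the nonlinear equation $\psi^2=\omega^2$. We look for $\psi$ near a
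large multiple of a closed form $\eta$ with $\eta^2=0$ and
$\omega\wedge\eta\ge0$. This form comes from a map $M\to S^2$ on whose fibres
$\omega$ is positive and whose critical set is a link in $Z$. We first find a
single positive surface $\Sigma$. On the complement of $\Sigma$ the map is
constructed by an $h$-principle, and it is then closed up by giving it a pole
of high order along $\Sigma$. Handles in the fibres allow us to solve
$\psi^2=\omega^2$ exactly.

The use of fibrations with singular circles is suggested by the work of
Auroux, Donaldson and Katzarkov \cite{ADK} on self-dual harmonic forms. There
the circles are the zeros of the form. In our situation each circle splits
into a zero circle of $\omega+\psi$ and one of $\omega-\psi$. Other borrowed
tools are credited where they are used.

\section{Preliminaries}

Everything is $C^\infty$, and $\omega$ is generic. Inequalities between
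$4$-forms refer to the orientation of $M$. Put $M_\pm=\{\pm\omega^2>0\}$. On
$Z\setminus\Lambda$ the line field $\K\cap TZ$ is orientable, and we let $v$
be a vector field spanning it.

The first lemma is a variant of \cite[Proposition 1]{ADK}.

\begin{lemma}\label{metric}
Let $\psi$ be a closed $2$-form with $\psi^2=\omega^2$, and let
$L_\pm\subset M_\mp$ be links. Assume that $\omega\wedge\psi>|\omega^2|$ outside
$L_+\cup L_-$, that $\omega\pm\psi=0$ along $L_\pm$, and that
$|(\omega\pm\psi)^2|\ge c\dist(\cdot,L_\pm)^2$ near $L_\pm$ for some $c>0$.
Then $\star_g\omega=\psi$ for some metric $g$.
\end{lemma}

\begin{proof}
Put $a=\omega+\psi$ and $b=\omega-\psi$. Then $a\wedge b=0$, $a^2>0$ off $L_+$
and $b^2<0$ off $L_-$. Every rank $3$ subbundle of $\bigwedge^2T^*M$ on which
the wedge product is positive definite is the bundle of self-dual forms of some
metric \cite[1.1.5]{DK}. We need one which contains $a$ and is orthogonal to $b$.

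In normal coordinates $p_1,p_2,p_3$ near $L_+$ write $a=\sum p_ia_i$, where the
$a_i$ are sections of $b^\perp$. The matrix $(a_i\wedge a_j)$ is positive
definite near $L_+$, so we take the span of the $a_i$. Near $L_-$ we write
$b=\sum p_ib_i$ with $b_i\in a^\perp$ and take the orthogonal complement of the
$b_i$. At any other point the possible choices correspond to the positive
planes in $\langle a,b\rangle^\perp$, which has signature $(2,2)$. They form a
contractible space, so the subbundle extends over $M$.
\end{proof}

Next comes a version of the normal form of \cite{Ma,CGW}.

\begin{lemma}\label{chart}
An embedded circle in $Z\setminus\Lambda$ which is nowhere tangent to $v$,
parametrized by $x\in\R/2\pi\mathbb Z$, is the set $\{y=t=s=0\}$ in positively
oriented coordinates $(x,y,t,s)$ with
$$\omega=dx\wedge dy+t\,dt\wedge ds.$$
\end{lemma}

\begin{proof}
On an annulus in $Z$ through the circle and transverse to $v$, choose $y$ with
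$\omega=dx\wedge dy$. Flow along $v$ to define $s$. Then flow along a vector
field which lies in $\K$ on $Z$ and points into $M_+$ to define $t$. The form
$\omega-dx\wedge dy$ vanishes at the points of $Z$, so it equals $d(t^2\alpha)$.
Transversality gives $\alpha(\partial_s)\ne0$, and we make this positive by
the choice of the sign of $s$. Interpolate linearly between $\alpha$ and $ds/2$.
The squares of the resulting $2$-forms are $t$ times volume forms. Hence
Moser's vector field is smooth and vanishes on $Z$, and its flow gives the
coordinates.
\end{proof}

We call such coordinates a \emph{standard chart}, and write $z=(x,y)$,
$w=t+is$ and $\vol=dx\wedge dy\wedge dt\wedge ds$.

\begin{defn}
For a complex valued map $f=f_1+if_2$ put $\eta_f=df_1\wedge df_2$. The map is
positive if $\omega\wedge\eta_f>0$. The connected components of the fibres of a
positive map are its leaves.
\end{defn}

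At a point of $Z$, positivity says that $df:\K\to\C$ is an isomorphism which
preserves a fixed orientation of $\K$. In a standard chart
\begin{equation}\label{pos}
\omega\wedge\eta_f=(J_wf+tJ_zf)\,\vol ,
\end{equation}
where $J_w$ and $J_z$ are the real Jacobians in the indicated variables.

\begin{defn}
A circle $\Gamma\subset Z$ inside a standard chart is a model circle of $f$ if
$f|_\Gamma$ is finite-to-one and the following holds near $\Gamma$. There are
constants $\kappa,c>0$ and a surface $C$, locally a graph $w=w(z)$, which meets
$Z$ transversally in $\Gamma$, such that
$$\kappa J_zf=t,\qquad d_wf=0\ \text{ on } C,\qquad J_wf\ge c\dist(\cdot,C)^2 .$$
\end{defn}

By \eqref{pos}, $f$ is positive on a punctured neighbourhood of a model circle.

\begin{lemma}\label{model}
On a fixed neighbourhood of a model circle, the form
$\psi=K\eta_f+K^{-1}\kappa\,dt\wedge ds$ satisfies the hypotheses of
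Lemma~\ref{metric} for all large $K$.
\end{lemma}

\begin{proof}
We have $\psi^2=2\kappa J_zf\,\vol=\omega^2$, and
$$(\omega\pm\psi)^2=2(\omega^2\pm\omega\wedge\psi)
=\pm2K\bigl(J_wf+\kappa^{-1}(t\pm\kappa/K)^2\bigr)\vol .$$
Put $L_\pm=C\cap\{t=\mp\kappa/K\}$. Along $C$ we have
$\eta_f=\kappa^{-1}t\,dx\wedge dy$, so $\psi=\mp\omega$ along $L_\pm$.
\end{proof}

We shall use two cases of Gromov's $h$-principle. For the first see
\cite[2.2.3 and 3.4.2]{Gr} or \cite[Theorem 15.2.1]{EM}. The second is convex
integration for an open ample relation, \cite[2.4.3]{Gr} or
\cite[Theorem 18.4.1]{EM}.

\begin{proposition}\label{gromov}
(a) Let $Y$ be a symplectic manifold and $\mathcal R\subset J^1(Y,\C)$ an open
set invariant under Hamiltonian diffeomorphisms. Let $B\subset A$ be compact
polyhedra of positive codimension in $Y$. If the $1$-jet of a solution of
$\mathcal R$ near $B$ extends to a section of $\mathcal R$ near $A$, then the
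germ of this solution along $B$ extends to a solution near $A$.

(b) Let $v$ be a nowhere zero vector field on a manifold, and let $f$ be a
complex function near a closed subset $B$. If $df(v)$ extends to a nowhere zero
function on the manifold, then the germ of $f$ along $B$ extends to a function
with $df(v)\neq0$ everywhere.
\end{proposition}

At a point where $\omega$ is nondegenerate, a positive $1$-jet consists of any
$df_1\ne0$ and any $df_2$ in an open half-space. The space of these jets is
homotopy equivalent to $S^3$, hence $2$-connected. So by (a), \emph{in a
symplectic $4$-manifold positive maps extend over polyhedra of dimension at
most $3$.} They also extend over $4$-dimensional regions, if a small part of
the boundary is left free.

\begin{lemma}\label{ext}
Let $N$ be a compact connected domain with smooth boundary in a symplectic
$4$-manifold, oriented in either way. Let $O\subset\partial N$ be open and
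nonempty, and let $f$ be positive near $\partial N$. Then some positive map
defined near $N$ agrees with $f$ near $\partial N\setminus O$.
\end{lemma}

\begin{proof}
Triangulate $N$ and take a fine standard subdivision \cite{Wh}. Each
$4$-simplex then lies in a Darboux chart, where after rescaling it is
$C^1$-close to an affine simplex from a compact family. Choose a spanning tree
of the dual graph whose root has a facet in $O$. Call this facet the free facet
of the root. The free facet of any other $4$-simplex is the one it shares with
its parent. Extend $f$ to a neighbourhood of the $3$-skeleton, and treat the
$4$-simplices in turn, children before parents. It suffices to show the
following: if $\Delta\subset\R^4$ is one of them, and $\partial_0\Delta$ is the
union of its non-free facets, then a positive germ along $\partial_0\Delta$
extends over $\Delta$.

Let $e$ be the vector pointing to the barycentre of the free facet from the
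opposite vertex, and put $\Omega=\Delta+[0,\infty)e\subset\R^4$. Its boundary
consists of $\partial_0\Delta$ and a $3$-dimensional cylindrical wall. Define
$f$ to be a positive linear map on a half-space which contains the end of
$\Omega$ and is far from $\Delta$, and extend it over the rest of the wall. Now
$f$ is defined and positive near $\Omega\setminus\Int A$, for a compact set
$A\subset\Int\Omega$. Choose $R$ such that $A+Re$ misses $\Delta$. The set
$A+[0,R]e$ is compact in $\Int\Omega$. Cutting off the linear Hamiltonian of
the translation near this set gives a symplectomorphism $\phi$, compactly
supported in $\Int\Omega$, with $\phi(A)=A+Re$. The required extension is
$f\circ\phi^{-1}$.
\end{proof}

\section{Proof of Theorem \ref{main}}

We start with necessity. Let $\omega$ be harmonic and not symplectic. It is
nonzero, hence not exact. By transversality $\omega^2$ takes both signs. So the
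self-dual and anti-self-dual parts of $\omega$ are both nonzero. They are
harmonic, and therefore $b^+>0$ and $b^->0$.

We turn to sufficiency. A symplectic form is harmonic for a compatible metric.
So assume that $Z\ne\emptyset$ and that (b) holds. The proof takes seven steps.

\subsection*{Step 1. A positive surface}

\begin{lemma}\label{surface}
There is a closed connected oriented embedded surface
$\Sigma\subset M\setminus\Lambda$ with $\omega|_\Sigma>0$ and
$\Sigma\cdot\Sigma=0$ which has the following properties.
\begin{itemize}
\item[(i)] The set $E=\Sigma\cap Z$ is a finite union of disjoint annuli and
meets every component of $Z$. Each annulus lies in a standard chart in which
$\Sigma=\{s=0,\ t=T(y)\}$, where $T=0$ for $|y|\le y_0$ and $yT(y)>0$ for
$|y|>y_0$.
\item[(ii)] Some component of $\Sigma\setminus E$ has genus at least $4$.
\end{itemize}
\end{lemma}

\begin{proof}
An indefinite unimodular form represents zero \cite[Chapter V]{Se}, so its
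isotropic vectors span over $\mathbb Q$. As $[\omega]\neq0$, there is an
integral homology class of square zero and positive $\omega$-area. Represent it
by a map $j$ of a connected surface. We take $j$ transverse to $Z$, meeting
every component of $Z$, and mapping a subsurface of genus $4$ into
$M\setminus Z$.

The circles $j^{-1}(Z)$ cut the surface into pieces. Dragging one of these
circles inside $Z$ transfers the area which it sweeps out from one adjacent
piece to the other, and any real amount can be swept out. So we may give every
piece positive area. After a perturbation the circles are disjointly embedded
in $Z\setminus\Lambda$ and nowhere tangent to $v$. Without changing the areas,
arrange that $j(x,y)=(x,y,y,0)$ near them, in oriented coordinates on the
surface and standard charts. Then $j^*\omega+d\lambda>0$ for some $1$-form
$\lambda$ supported in the interiors of the pieces.

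We realize $d\lambda$ by Nash twists, cf. \cite[3.4.2]{Gr}. Write $\lambda$ as
a finite sum of forms $\frac12\rho^2dx$, each supported in a coordinate square
$(x,y)$ whose image lies in a Darboux chart. Consider one of them. After a
$C^\infty$-small perturbation $j_y\ne0$ on the square. Choose vector functions
$e_1,e_2$ on the square with
$$\omega(e_1,e_2)=1,\qquad\omega(e_i,j_y)=0,\qquad\omega(e_i,\partial_ye_l)=0 .$$
The last condition is obtained by parallel transport along the $y$-lines in a
symplectic plane bundle orthogonal to $j_y$. The map
$$j+n^{-1/2}\rho\,(\cos(nx)\,e_1+\sin(nx)\,e_2)$$
is $C^0$-close to $j$ and pulls $\omega$ back to
$j^*\omega+d(\frac12\rho^2dx)+O(n^{-1/2})$. After treating all the summands we
have $j^*\omega>0$. So $j$ is an immersion. We may assume that it has only
transverse double points, none of them in $Z$.

Call a double point good if its sign is the sign of $\omega^2$ there. Let $q$
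be a double point which is not good. We move it across $Z$. The two tangent
planes at $q$ are not $\omega$-orthogonal, so they are annihilated by two
covectors with nonzero Poisson pairing. Compactly supported Hamiltonian
diffeomorphisms of a component of $M\setminus Z$ act transitively on symplectic
frames. So we may assume that $q=(0,0,t_0,0)$ in a standard chart, with $t_0$
small, and that the covectors are $ds$ and $dt$. After a $C^1$-small
perturbation the two branches near $q$ are graphs
$$\{t=T_1(z),\ s=0\}\qquad\text{and}\qquad\{t=t_0,\ s=S(z)\}$$
over a disc around $z=0$, and nothing else meets a thin box over this disc
around the segment $\{z=s=0,\ |t|\le2|t_0|\}$.

The form $\omega$ equals $dx\wedge dy$ on both graphs, whatever $T_1$ and $S$
are. Multiply $S$ by a function with values in $(0,1]$ which equals $1$ near
the boundary of the disc and $\delta$ on the half-size disc. This creates no
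intersections. Then subtract $2t_0\chi(z)$ from the $t$-coordinates of both
graphs, where $\chi$ is a fixed cut-off function supported in the half-size
disc with $\chi(0)=1$. On the new graphs $\omega=(1+O(\delta))\,dx\wedge dy$,
which is positive for small $\delta$. The double point now has $t=-t_0$, and it
is good.

So we may assume that all double points are good. They can then be made
$\omega$-orthogonal \cite[Lemma 2.3]{Go} and smoothed symplectically. We get an
embedded positive surface in the same class, which we make transverse to $Z$.
By positivity its circles of intersection with $Z$ are nowhere tangent to $v$.
In a standard chart of such a circle the surface is a graph $w=w(z)$ with
$w(x,0)=0$. Changing $z$ to $-z$ if necessary, we have $\partial t/\partial y>0$
on it. Cut off within $|y|\le\delta$ to obtain the shape (i). The slopes stay
bounded and $t=O(\delta)$, so positivity is preserved. None of the moves has
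destroyed (ii).
\end{proof}

Choose a thin tubular neighbourhood $\nu=\Sigma\times\{u\in\C:|u|\le r_0\}$,
oriented as a product, whose fibres are $\omega$-orthogonal to $\Sigma$ along
$\Sigma$. We denote the projection to $\Sigma$ by $z$. Near each annulus of $E$
we take the fibre over $(x,y)$ to be
\begin{equation}\label{tube}
w\longmapsto(x+TT'\im w,\ y,\ T+\re w,\ \im w),
\end{equation}
and we arrange that $u=e^{ikx}w$ for an integer $k$. Over $E$ itself, $(z,w)$
are then the coordinates of the standard chart. For small $r_0$ the form
$\omega$ is positive on all the surfaces $\Sigma\times\{u\}$. Call a map
\emph{horizontal} if it depends on $u$ only. A horizontal map with positive
Jacobian in $u$ is positive.

\subsection*{Step 2. A map near $Z$}

Near $\nu\setminus\Sigma$ define the positive map
\begin{equation}\label{std}
f=(1-|u|^3)\,\bar u/|u| .
\end{equation}
Extend $df_1|_\K$ to a section of $\K^*$ over $Z\setminus E$ which is
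transverse to zero. Its zero set is a link $\Gamma_0\subset Z\setminus\nu$. By
general position $\Gamma_0$ misses $\Lambda$ and is nowhere tangent to $v$.

In a standard chart of a component of $\Gamma_0$ put
$$f=G\bigl(x+i(yw-w^2/2)\bigr),$$
where $G$ is an area preserving immersion into $\C$ of a neighbourhood of the
real circle in $\C/2\pi\mathbb Z$. Then $J_zf=t$ and $J_wf=|w-y|^2$, so we have
a model circle with $C=\{w=y\}$. On $Z$ we have $df|_\K=dG\circ i(y-is)\,dw$.
Its degree on a meridian is $\pm1$, and the sign is reversed by the change of
chart $z\mapsto-z$. Its degree on a longitude can be prescribed through the
rotation number of $G$. So we can match the homotopy class of our section on
the punctured neighbourhood. It follows that $df|_\K$ extends from the
neighbourhoods of $\nu$ and $\Gamma_0$ to an orientation preserving isomorphism
$\Phi:\K\to\C$ over $Z\setminus(E\cup\Gamma_0)$.

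Along each component of $\Lambda$ extend $\Phi$ to $TM$, and perturb it so that
it does not vanish on the velocity vector of the component. After multiplying
$\Phi$ by a null-homotopic function with values in $\C\setminus0$, its value on
this vector is the velocity of a closed immersed curve. Then $\Phi$ is the
differential along $\Lambda$ of a map $f$, which is positive near $\Lambda$.

By Proposition~\ref{gromov}(b), applied with $\Phi(v)$, the map $f|_Z$ extends
over the rest of $Z$ with $df(v)\neq0$. Positivity there asks that the
derivative along a vector of $\K$ transverse to $Z$ lie in an open half-plane.
This is a convex condition. Hence $f$ extends to a neighbourhood of
$(Z\cup\nu)\setminus\Sigma$, and is positive except on the model circles
$\Gamma_0$.

\subsection*{Step 3. Handles in the leaves}

A \emph{block} is an embedded product $S\times\Omega\subset M\setminus Z$,
where $S$ is a compact connected surface of genus $2$ with boundary,
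$\Omega\subset\R^2$ is open, and each $S\times\{b\}$ lies in a leaf. We want
disjoint blocks which meet all leaves. It will be enough to treat the leaves
through a $2$-skeleton.

Fix a compact connected surface $\Sigma'\subset\Sigma\setminus E$ whose interior
contains disjoint surfaces $S_1,S_2$, each of genus $2$ with connected boundary.
Let $P$ be the $2$-skeleton of a smooth triangulation of $M$. Then
$M\setminus P$ retracts to a graph, so $\omega$ is exact on it. After an isotopy
of $P$ and a decrease of $r_0$, we may assume that $P$ misses $\Gamma_0$ and is
transverse to the surfaces $\Sigma\times\{u\}$, and that $P\cap\nu$ lies over
$\Int\Sigma'\setminus(S_1\cup S_2)$. Put
$$\nu'=\bigl(\Sigma'\times\{|u|\le r_0/2\}\bigr)\cup
\bigl((S_1\cup S_2)\times\{|u|\le r_0\}\bigr),\qquad
P'=P\setminus\{|u|<r_0/2\}.$$

Extend $f$ positively over $P\setminus\Sigma$, and let $U$ be its open domain.
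By jet transversality, after a small perturbation away from $\nu\cup\Gamma_0$ no
leaf has contact of infinite order with $Z$, or with a simplex of $P$, at a
point of $P'$. So arbitrarily near any such point its leaf leaves $Z\cup P$.

The kernel of the $3$-form $\omega\wedge df_1$ is a line field on which $df_1=0$
and $df_2\neq0$. Completing $f$ by two first integrals $p=(p_1,p_2)$ of this
line field gives local coordinates $(f_1,f_2,p)$ in which
\begin{equation}\label{shear}
(f_1,\ f_2-h(p))\quad\text{is positive for every function } h .
\end{equation}
Cover $P\setminus\Int\nu$ by finitely many small compact product boxes in such
charts. We take them disjoint from $\nu'$, and such that no plaque
$\{f=\mathrm{const}\}$ of a box lies in $Z\cup P$.

For a square $Q\subset\C$, let $nQ$ be the concentric square $n$ times larger.
We choose finitely many disjoint discs $D=30Q\times\{p_0\}$ in these charts,
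missing $Z\cup P\cup\nu'$, such that every plaque of every box meets one of the
sets $\Int Q\times\{p_0\}$. This is done box by box. The earlier discs meet a
plaque in a discrete set, so a small $Q$ centred at its value works for an open
set of points $p_0$. Finitely many such squares suffice, and we give them
different points $p_0$.

Every point of $P'$ can be joined inside its leaf, avoiding all the discs,
either to $S_1\times\{|u|<r_0\}$ or to a punctured neighbourhood of some
$\Int Q\times\{p_0\}$. By compactness there is $\delta>0$ such that these paths
can be chosen to avoid the sets $B_D=30Q\times\{|p-p_0|\le\delta\}$, and in the
second case to end on $\Int Q\times\{|p-p_0|=2\delta\}$. We also require the
sets $30Q\times\{|p-p_0|\le2\delta\}$ to miss each other and $Z\cup P\cup\nu'$.

Remove each $B_D$ from $U$ and put back four ribbons, as follows. Let
$R_1,\dots,R_4$ be thin open strips along four diameters of the disc
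$|p-p_0|<2\delta$, which meet each other only in $|p-p_0|<\delta/3$. Let
$\chi(p)$ be a cut-off function equal to $1$ on this inner disc and to $0$ for
$|p-p_0|\ge2\delta/3$. Let $2r$ be the side of $Q$. The $l$-th ribbon is the
open set
$$\{p\in R_l,\ \ (f_1,\,f_2-5lr\chi(p))\in\Int 2Q\},$$
and on it we replace $f$ by $(f_1,\,f_2-5lr\chi(p))$. The ribbons are disjoint,
and the new map is positive by \eqref{shear}. For each value in $Q$ its fibre
contains an annulus with four pairwise interlaced bands, which has genus $2$.
So we get disjoint blocks $S\times\Int Q$ with compact closures in the new
domain $U$.

Call these blocks and $S_1\times\{|u|<r_0\}$ the \emph{targets}. Every point of
$P'$ is joined to a target by a path in its leaf. By compactness all these paths
can be taken in a compact subset of $U$.

\subsection*{Step 4. Extension to $M\setminus\Sigma$}

Put $\rho=|u|^3$, and over $E$ put $\theta=\arg w$. There
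$$\omega=dx\wedge dy+\tfrac13\cos\theta\,d\rho\wedge d\theta .$$
Let $Y$ be a component of $M\setminus Z$. It is adjacent to an annulus of $E$.
So there is a small open box $O$ in the variables $(x,y,\theta)$, with closure
in $\{z\in\Int E,\ \cos\theta\ne0\}$, such that $O\times\{0<\rho<\delta\}$ lies
in $Y$. Attach $O\times\{|\rho|<\delta\}$ to $Y\setminus\Sigma$ along this set.
The formula above makes the result a connected symplectic manifold $\hat Y$,
and \eqref{std} extends positively to the new part.

The set $Y\setminus(U\cup\Sigma)$ is compact. Take a compact smooth
neighbourhood $N_0$ of it in $Y\setminus\Sigma$ which misses $P$, $\nu'$, the
closures of the blocks, and a compact set containing the paths of Step 3. The
first three of these sets do not separate $\hat Y$, since they are polyhedra of
dimension at most $2$ or regular neighbourhoods of such. So we can connect the
components of $N_0$ to each other, and to a point with $\rho<0$, by arcs
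avoiding them. Generic arcs are nowhere tangent to the leaves, and so meet each
leaf in a discrete set. Reroute the paths of Step 3 around these points. By
compactness of $P'$ they then avoid a thin regular neighbourhood $N$ of the
union of $N_0$ and the arcs.

Apply Lemma~\ref{ext} to $N$, leaving the part $\rho<0$ of its boundary free.
Then discard the points with $\rho<0$. Having done this for every $Y$, we have a
map $f:M\setminus\Sigma\to\C$ which is positive off $\Gamma_0$. The blocks, the
paths and $f|_{\nu'}$ are intact. For small $\rho$ the map $f$ is smooth in
$(z,\arg u,\rho)$ up to $\rho=0$, and is given by \eqref{std} except over a
compact set $E_0\subset\Int E$. Over $E$ it satisfies
\begin{equation}\label{bdry}
J_{(\rho,\theta)}f+\tfrac13\cos\theta\,J_zf>0,\qquad\text{including at }\rho=0 .
\end{equation}
All further changes of $f$ take place so close to $\Sigma$ that they do not
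touch the paths or the ribbon blocks.

\subsection*{Step 5. A meromorphic filling}

Let $\D=\Sigma\times\{|\zeta|\le1\}$. It will be glued in by
$u=\varepsilon\zeta$. Regard $f|_{\rho=0}$ as a function on $\partial\D$, and
let $c_n(z)$ be its Fourier coefficients. For large $m$ and small nonzero
constants $\delta_i$, the function
$$F=\sum_{|n|<m}c_n(z)\zeta^n+\delta_0\zeta^{-m}+\delta_1\zeta+\delta_2\zeta^2$$
is $C^1$-close to it on $\partial\D$. Add the difference, times a fixed cut-off
function of $\rho$, to $f$. Then $f|_{\rho=0}=F|_{\partial\D}$, the map $f$ is
still positive, and \eqref{bdry} still holds. Over $\Sigma\setminus E_0$ both
maps are horizontal. Near $E$ we rotate $\zeta$ by $e^{-ikx}$, so that
$w=\varepsilon\zeta$ there, and we put $\tau=\re\zeta$.

The set $C=\{\partial_\zeta F=0\}$ is compact and misses the pole. Choose
$\delta_1,\delta_2$ generic. By Sard's theorem only finitely many points of $C$
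satisfy $\partial_\zeta^2F=0$. These \emph{degenerate} points lie over $E_0$ and
have $\tau\ne0$. The rest of $C$ consists locally of \emph{sheets}
$\zeta=\zeta_C(z)$, and $0$ is a regular value of $\tau$ on them. Near a sheet
\begin{equation}\label{branch}
F=g(z)+a(z)W^2+O(W^3),\qquad W=\zeta-\zeta_C(z),\quad a\neq0 ,
\end{equation}
and on it $J_zF$ is the Jacobian $Jg$ of $g=F|_C$.

At points of $C\cap\partial\D$ we have $\partial_\theta f=0$. So they lie over
$E_0$, and $\tau J_zF>0$ there by \eqref{bdry}. In view of \eqref{pos}, our aim
is to make $J_zF$ have the sign of $\omega^2$ on all of $C$. We use two
operations. Both leave $F$ unchanged near $\partial\D$, keep it holomorphic in
$\zeta$ near $C$, and keep $J_\zeta F>0$ away from $C$ and the pole.
\begin{itemize}
\item[(A)] Compose $F$ with a fibrewise diffeomorphism of $\D$ which is a
translation near each point of $C$. By isotopy extension, this realizes any
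motion of the sheets and of the pole in the interior of $\D$ during which the
points in each fibre remain distinct. Using $W\mapsto e^{h(z)}W$ in place of a
translation multiplies $a$ by $e^{2h}$. The map $g$ does not change.
\item[(B)] Add $\chi(W)(\tilde g-g)$ to $F$, where $\chi$ is a cut-off function
equal to $1$ near $0$. On a given compact part of the interior of the sheets,
this replaces $g$ by any sufficiently $C^0$-close map $\tilde g$.
\end{itemize}

\emph{Correcting the signs.} Let $\varsigma=\pm1$ be the sign of $\omega^2$ on
$\Sigma\setminus E$, extended continuously to $\partial E$. Use (A) over a thin
neighbourhood of $\partial E$ to contract and translate the sheets and the
pole, so that $\varsigma\tau>0$ on $C$ over $\partial E$. We keep $0$ a regular
value of $\tau|_C$. Near each interior degenerate point add to $F$ a $C^0$-small
function of $z$ with a suitable differential, cut off in $\zeta$ away from $C$.
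This gives $\tau J_zF>0$ at that point. Call the \emph{required sign} at a point
of $C$ the sign of $\tau$ if the point lies over $E$, and $\varsigma$ otherwise.
Now $J_zF$ has the required sign outside the interior of a compact surface
$C_1$ contained in the interior of the sheets.

We construct a $C^0$-approximation $\tilde g$ of $g$ on $C_1$, equal to $g$ near
$\partial C_1$. Over a neighbourhood of $\Sigma\setminus\Int E$ the map $g$ is
locally constant, and we put $\tilde g=g+g'(z)$. Here $g'$ is an immersion of
that neighbourhood into a tiny disc around $0$, with orientation $\varsigma$,
which maps $S_1$ and $S_2$ into disjoint closed discs $\Delta_1$ and
$\Delta_2$. It exists because every component of $\Sigma\setminus\Int E$ is a
disc with bands attached. Along each circle of $\{\tau=0\}$ over $E$,
approximate $g$ by an immersed curve. Extend it to a fold along the circle,
folded to the side for which $J\tilde g$ has the sign of $\tau$.

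Triangulate the rest of $C_1$ finely. Near the $1$-skeleton make $\tilde g$ an
immersion with the required sign. Extend it over each triangle, with values in
a small disc, as a map with only folds and cusps \cite{Wh2}. In particular
$J\tilde g$ vanishes transversally.

Choose a point inside each triangle, so that these points lie in different
fibres of $\D$. From each of them draw an embedded path in its fibre which
avoids the pole and the other points of $C$, and which crosses $\{\tau=0\}$
once, transversally. Take a small disc $B\subset C$ around the point, such that
over $z(B)$ a thin neighbourhood of the path contains $B$ and meets neither the
pole nor another sheet. We may assume that the discs $z(B)$ are disjoint.
Compose $\tilde g$ with a diffeomorphism supported inside the triangle, so that
$J\tilde g$ has the required sign on the triangle outside a compact subset of
$\Int B$. Now realize $\tilde g$ by (B), and rename it $g$. Then use (A) to move
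each disc $B$ within the neighbourhood of its path, until $\tau|_B$ is a
positive multiple of $Jg$.

At this point $\Gamma_1=C\cap\{z\in E,\ \tau=0\}$ is the singular link of $g$,
and $J_zF$ has the required sign on $C\setminus\Gamma_1$. A $C^0$-small move (A)
gives $\tau=Jg$ on $C$ near $\Gamma_1$.

\emph{The first order condition on $\Gamma_1$.} At a point of $\Gamma_1$ choose
a basis $(l,k)$ of the $z$-plane with $dx\wedge dy\,(l,k)=1$ and $dg(k)=0$. Put
$V=dg(l)\ne0$ and $\lambda=d\zeta_C(k)$. The product $\bar V\lambda$ does not
depend on the basis. By \eqref{branch}, in the fibre through this point
$$J_zF=\im(-2a\bar V\lambda W)+O(W^2),\qquad \tau=\re W .$$
We claim that we can arrange
\begin{equation}\label{first}
2a\bar V\lambda=-i\quad\text{along }\Gamma_1 .
\end{equation}
The number $\re\lambda=dJg(k)$ vanishes exactly at the cusps, and changes sign
there. A $C^0$-small change of $\im\zeta_C$ makes $\im\lambda$ nonzero at each
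cusp, with a sign of our choice. Then $a\bar V\lambda$ has a winding number on
each circle of $\Gamma_1$. If these numbers vanish, \eqref{first} is achieved by
changing $a$ as in (A).

To change a winding number, insert a swallowtail. Near a fold point write
$g=(X,Y^2)$ in local coordinates. Replace $Y^2$ on a small set by a function
whose $Y$-derivative is small and vanishes transversally on an S-shaped curve
with two nondegenerate vertical tangencies. Restore $\tau=Jg$ by (A). This
creates two cusps. In the frame $(\partial_X,\partial_Y)$ the first component
of $V$ stays equal to $1$, while $\re\lambda$ changes sign twice. The two ways
of giving $\im\lambda$ opposite signs at the new cusps change the winding number
by $+1$ and $-1$. This proves the claim.

\emph{The exact condition near $\Gamma_1$.} Now $J_zF-\tau$ vanishes on $C$ near
$\Gamma_1$, and its differential vanishes along $\Gamma_1$. Let $n(z)$ be a unit
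complex number, defined up to sign on $C$ near $\Gamma_1$, which is normal to
$V$ along $\Gamma_1$. Consider the equation
$$J_z(F+hn)=\tau$$
for a real function $h$, with the same sign ambiguity. It is a quasilinear first
order equation. Along $\Gamma_1$, for $h=0$, its characteristic direction is $k$
with $\zeta$ fixed, and $dW=-\lambda$ on this vector. Extend the line
$\lambda\R$ from $\Gamma_1$ to nearby points of $C$. The hypersurface
$H=\{W\in i\lambda\R\}$ contains $C$ and is noncharacteristic near $\Gamma_1$.
So there is a unique solution near $\Gamma_1$ with $h|_H=0$, and $hn$ is well
defined.

The equation gives $dh=0$ on $C$. Differentiating it shows that along
$\Gamma_1$ the Hessian of $h$ annihilates the characteristic direction. The
Hessian also vanishes on $TH$, so it is zero along $\Gamma_1$. With
$d=\dist(\cdot,\Gamma_1)$ we get $h=O(d|W|^2)$ and $d_\zeta h=O(d|W|)$. Replace
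$F$ by $F+\chi(d/\delta)hn$. This does not change the $1$-jet of $F$ on $C$, and
it changes $d_\zeta F$ by $O(\delta|W|)$. So for small $\delta$ we still have
$J_\zeta F\ge c|W|^2$ there, and now $J_zF=\tau$ near $\Gamma_1$.

\subsection*{Step 6. The form $\eta$}

For $|u|\le\varepsilon$ redefine $f$ to be $F$, with $u=\varepsilon\zeta$. For
$|u|\ge\varepsilon$ replace the argument $\rho$ of $f$ by
$\rho-\varepsilon^3\chi(\rho)$, where $\chi$ is a fixed cut-off function equal
to $1$ near $0$. The two definitions agree on $|u|=\varepsilon$. For small
$\varepsilon$ the outer map is positive up to $|u|=\varepsilon$. Over $E$ this
follows from \eqref{bdry} and compactness, and elsewhere the map is horizontal.
We check the inner map.

Over $E$, by \eqref{pos}, $\omega\wedge\eta_f$ is a positive multiple of
$$J_\zeta F+\varepsilon^3\tau J_zF .$$
On a fixed neighbourhood of $C$ both terms are nonnegative, and they vanish
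together only on $\Gamma_1$. The circles of $\Gamma_1$ are model circles with
$\kappa=\varepsilon$.

Over $\Sigma\setminus\Int E$ write
$\omega=A\,z^*(\omega|_\Sigma)+\omega_{zu}+B\,du_1\wedge du_2$. We have
$A=1+O(|u|)$, and the mixed part $\omega_{zu}$ is $O(|u|)$ by orthogonality.
Away from the pole, $\omega\wedge\eta_f$ is therefore a positive multiple of
\begin{equation}\label{est}
A\,J_\zeta F+O(\varepsilon^2|d_\zeta F|)+\varepsilon^2B\,J_zF .
\end{equation}
On a fixed neighbourhood of $C$ the coefficient $2AB+O(\varepsilon^2)$ of
$\omega^2$ has sign $\varsigma$ and size at least $c\varepsilon$. This is clear
away from $\partial E$. Near $\partial E$ it holds because
$t=T(y)+\varepsilon\tau$ by \eqref{tube}, with $\varsigma T\ge0$ and
$\varsigma\tau>0$. So on this neighbourhood \eqref{est} is at least
$c_1|d_\zeta F|^2-c_2\varepsilon^2|d_\zeta F|+c_3\varepsilon^3$, with constants
$c_i>0$. This is positive for small $\varepsilon$.

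In both regions the term $J_\zeta F$ dominates away from $C$ and the pole. Near
the pole $F=\xi^{-m}$ for an oriented fibre coordinate $\xi$. The same formulas
show that the map $\xi$, and hence $f$, is positive there for small
$\varepsilon$.

Fix $\varepsilon$. Positivity is a convex condition on the derivative normal to
a hypersurface. So mollifying in $|u|$ near $|u|=\varepsilon$ makes $f$ smooth
and keeps it positive, and keeps it horizontal where it was. Let $\eta=\eta_f$,
except that close to the pole we replace
$\eta_f=m^2|\xi|^{-2m-2}\eta_\xi$ by a smooth positive function of $\xi$ times
$\eta_\xi$. Put $\Gamma=\Gamma_0\cup\Gamma_1$. Then $\eta$ is a closed form on
$M$ with
$$\eta^2=0,\qquad\omega\wedge\eta>0\ \text{ on }M\setminus\Gamma .$$
The leaves of $\ker\eta$ in $M\setminus\Gamma$ are those of $f$, together with
the pole $\Sigma_\infty$. The latter is connected and meets every component of
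$M\setminus Z$.

\begin{lemma}\label{blocks}
There are finitely many disjoint blocks $S\times\Omega$, and relatively compact
open sets $\Omega'\subset\Omega$, such that every leaf meets one of the sets
$S\times\Omega'$.
\end{lemma}

\begin{proof}
First we show that every leaf $L$ meets $P$. Suppose that $L$ does not. If $L$
is compact, this contradicts Stokes' theorem, since $\omega$ is exact on
$M\setminus P$. Otherwise $\bar L\setminus L$ is a finite subset of $\Gamma$,
which misses $P$. At a point of this set $df$ has rank one, because $dJ_zf\ne0$.
So after a linear change of the target, $df_1\ne0=df_2$ there. The lower bound
for $J_wf$ shows that the Hessian of $f_2$ in $w$ is nondegenerate. By the Morse
lemma with parameters, in suitable coordinates $(Y,w)$ on the level
hypersurface of $f_1$ the fibre of $f$ is $\{q(w)=\varphi(Y)\}$. Here $q$ is a
nondegenerate quadratic form and $\varphi=O(Y^2)$. For a fixed large $A$, the
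fibre meets the boundary of $\{|Y|\le\delta,\ |w|\le A\delta\}$ in curves of
total length $O(\delta)$. Remove these boxes from $L$, for generic $\delta$. By
Stokes' theorem the remaining $\omega$-area is $O(\delta)$. As $\delta\to0$
this contradicts positivity.

Next we find blocks in $\nu'$. There $f=R(u)+\sum_j\chi_j(u)g'(z)$, where $R$ is
horizontal and $\chi_j$ is a cut-off function near the critical point $u_j$ of
$R$. For $i=1,2$ let $X_i\subset\nu'$ be the union over $j$ of the sets
$\{\chi_j=1,\ f-R(u_j)\in\Delta_i\}$. Since $g'$ and the $\Delta_i$ are tiny,
these sets stay away from the boundary of $\{\chi_j=1\}$. So $X_1$ and $X_2$ are
disjoint unions of leaves of $\nu'$.

Over $S_i$ the foliation is pulled back by $g':S_i\to\Delta_i$ from the
foliation by level sets of $R(u)+\sum\chi_j(u)c$, with $c\in\Delta_i$. Outside
the set corresponding to $X_i$, the leaves of the latter are compact and
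transverse to the fibres. So they are graphs over the disc $\Delta_i$. Hence
$(S_i\times\{|u|<r_0\})\setminus X_i$ is a block. A leaf of
$\Sigma'\times\{|u|\le r_0/2\}$ is compact and its projection to $\Sigma'$ is
open, hence onto. It misses $X_1$ or $X_2$, so it meets one of these two blocks.

Take these two blocks and the ribbon blocks. By the last paragraph and Step 3,
the leaf through any point of $P$ meets one of them. The sets $\Omega'$ exist
because $P$ is compact.
\end{proof}

\subsection*{Step 7. The equation $\psi^2=\omega^2$}

In each block choose closed $1$-forms $\alpha_1,\dots,\alpha_4$, compactly
supported in $\Int S$, with
$\int\alpha_1\wedge\alpha_2=\int\alpha_3\wedge\alpha_4=1$, such that the
supports of the first two miss those of the last two. Let $b_1,b_2$ be the
coordinates on $\Omega$, and let $\chi\in C_c^\infty(\Omega)$ equal $1$ on
$\Omega'$. Let $\beta$ be the sum over the blocks of the forms
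$$d(\chi b_1)\wedge\alpha_1+d(\chi b_2)\wedge\alpha_3 .$$
Then $d\beta=0$ and $\beta^2=\eta\wedge\beta=0$.

\begin{lemma}\label{linear}
Every $4$-form with compact support in $M\setminus\Gamma$ can be written as
$\beta\wedge\xi_1+\eta\wedge\xi_2$, where $\xi_1,\xi_2$ are closed $2$-forms with
compact support in $M\setminus\Gamma$ and $\eta\wedge\xi_1=0$.
\end{lemma}

\begin{proof}
The forms which can be so written make up a vector space $\mathcal S$. In a
foliated chart or in a block, a compactly supported $4$-form whose integral
along the leaves vanishes equals $\eta\wedge d\lambda$ with $\lambda$ compactly
supported. So it lies in $\mathcal S$. Hence, as in Haefliger \cite{Ha}, a form
with small support can be moved modulo $\mathcal S$ along any path in a leaf.

Let $\mu$ have small support and integral zero. By Lemma~\ref{blocks} we may
move it into a block, over a disc in $\Omega'$. Its integral along $S$ is then
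$d(h_1db_1+h_2db_2)$ with $h_i\in C_c^\infty(\Omega')$. This is also the
integral along $S$ of
$\beta\wedge(dh_1\wedge\alpha_2+dh_2\wedge\alpha_4)$. So $\mu\in\mathcal S$.
Since $M\setminus\Gamma$ is connected, $\mathcal S$ contains all compactly
supported forms of integral zero.

Finally, $\omega$ is cohomologous to a form $\omega'$ which vanishes near
$\Gamma$. We have $\eta\wedge\omega'\in\mathcal S$ and
$\int\eta\wedge\omega'=\int\eta\wedge\omega>0$.
\end{proof}

Let $\gamma$ be an exact form equal to $\kappa\,dt\wedge ds$ near each model
circle. Then $\omega^2-2\eta\wedge\gamma$ vanishes near $\Gamma$. Write it as
$2(\beta\wedge\xi_1+\eta\wedge\xi_2)$ by Lemma~\ref{linear}. For small
$\sigma>0$ put
$$\phi=\eta+\sigma\beta+\sigma^3\xi_1+\sigma^4(\xi_2+\gamma).$$
The error $e=\sigma^4\omega^2-\phi^2$ is supported in a fixed compact subset of
$M\setminus\Gamma$ and is $O(\sigma^5)$. Here and below the estimates hold in
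every $C^k$-norm. Since $\int\eta\wedge\omega'\neq0$, adding to $\phi$ a
multiple of $\omega'$ of size $O(\sigma^5)$ achieves $\int e=0$.

We now move the error off $Z$. Take an embedded arc in a leaf, from $p$ to $q$.
Let $k$ be a function near the arc which is constant on it and has nonzero
differential on the leaves. Fix a volume form $\mu$, and define a vector field
$X$ by $i_X\mu=dk\wedge\phi$. As $\sigma\to0$ it converges to a nowhere zero
field tangent to the arc. For any function $h$ we have the exact identity
$$(\phi+dh\wedge dk)^2=\phi^2+2X(h)\,\mu .$$
Let $e'=O(\sigma^5)$ be supported in a small neighbourhood of $p$. Solve
$2X(h)\mu=e'$ along the flow lines, with $h=0$ before they enter that
neighbourhood, and cut $h$ off near $q$. Then $h$ has compact support near the
arc. Adding $dh\wedge dk$ changes $\phi$ by $O(\sigma^5)$. It subtracts $e'$
from the error, and adds an $O(\sigma^5)$ form with the same integral which is
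supported near $q$.

Every leaf meets $M\setminus Z$, because the blocks lie there. So after a
partition of unity and finitely many such moves, $e$ is supported in a fixed
compact subset of $M\setminus Z$. Further moves along arcs in $\Sigma_\infty$
make its integral zero on each component of $M\setminus Z$. On these components
$\omega^2$ is a volume form and $\sigma^{-4}\phi^2=\omega^2+O(\sigma)$. Moser's
argument \cite{Mo} gives a diffeomorphism $\Psi=\mathrm{id}+O(\sigma)$,
supported in a fixed compact subset of $M\setminus Z$, with
$\Psi^*\phi^2=\sigma^4\omega^2$.

Put $K=\sigma^{-2}$ and $\psi=K\Psi^*\phi$. This form is closed and
$\psi^2=\omega^2$. On a fixed neighbourhood of $\Gamma$ it equals
$K\eta_f+K^{-1}\kappa\,dt\wedge ds$, so Lemma~\ref{model} applies there. Outside
this neighbourhood $\omega\wedge\eta$ is bounded away from zero, and so
$$\omega\wedge\psi=K(\omega\wedge\eta+O(\sigma))>|\omega^2|$$
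for small $\sigma$. By Lemma~\ref{metric} there is a metric $g$ with
$\star_g\omega=\psi$. Hence $\omega$ is harmonic for $g$, and Theorem~\ref{main}
is proved.

\section{Concluding remarks}

Some genericity is needed in Theorem~\ref{main}, and the absence of zeros is
not enough.

\begin{example}
Let $M$ be the nontrivial $S^2$-bundle over $S^2$, and let $\alpha$ be the
pull-back of an area form on the base. Volkov \cite[Example 1]{Vo} proved that
$\alpha$ is not intrinsically harmonic. However, $\alpha$ is not exact and $M$
is indefinite. By Corollary~\ref{dense}, $\alpha$ is a $C^\infty$-limit of
cohomologous intrinsically harmonic forms, and every generic form in its class
is intrinsically harmonic. So his obstruction disappears under perturbation.
\end{example}

The obstruction which does persist is not a lack of closed positive surfaces.

\begin{example}
Add an exact form to the Fubini--Study form on $\C P^2$ so that its square
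becomes negative somewhere, and perturb the result to a generic form $\omega$.
Neither $\omega$ nor any nearby closed form is intrinsically harmonic. On the
other hand, the proof of Lemma~\ref{surface} applies to the class of a line. It
gives an embedded $\omega$-positive surface which meets every component of
$\C P^2\setminus Z$. Hamiltonian isotopies carry this surface through any point
outside $Z$.
\end{example}

Theorem~\ref{main} does not decide the question for nongeneric forms. For forms
of constant rank $2$, in particular, it remains the problem of finding a
complementary foliation described in \cite{Vo}.

\end{document}
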